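\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\mathcal G}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Goeritz groups of strongly irreducible splittings]{Goeritz groups of strongly irreducible Heegaard splittings of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Goeritz group of a Heegaard splitting consists of the mapping classes of the Heegaard surface that extend over both handlebodies.
We prove that this group is finitely presented, and in fact of type $F_\infty$, for every strongly irreducible splitting of a closed orientable hyperbolic $3$-manifold.
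The proof applies mean curvature flow to all the leaves of a family of sweepouts at once.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $(V,W;\Sigma)$ be a Heegaard splitting of a closed orientable $3$-manifold $M$.
The orientation-preserving homeomorphisms of $M$ that take $V$ to itself form, up to isotopy through such maps, the {\it Goeritz group} $\G$ of the splitting.
Restriction to $\Sigma$ identifies $\G$ with the intersection of two handlebody subgroups of the mapping class group of $\Sigma$.
Minsky asked when this intersection is finite, finitely generated or finitely presented \cite{Go}.

Most of the known finite presentations are in genus two.
They were found for the $3$-sphere in \cite{Ak} and \cite{C}, for $\mathbb S^2\times\mathbb S^1$ in \cite{CK1}, and eventually for all reducible genus-$2$ splittings, see \cite{CK2}.
In higher genus, Iguchi \cite{Ig2} proved finite presentability for once-stabilized splittings of high Hempel distance.
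A splitting is {\it strongly irreducible}, or of distance at least two, if every essential disk in $V$ meets every essential disk in $W$.
The group $\G$ is finite if the distance is large \cite{N}, and indeed if it is at least four \cite{J}; see \cite{Z} for distance three.
In distance two it can be infinite, as splittings induced by open books show \cite{JR}.
The closest result to ours is again due to Iguchi \cite{Ig1}.
Building on \cite{CGK}, he showed that the Goeritz group of a strongly irreducible splitting of a closed hyperbolic $3$-manifold is finitely generated.

We settle the question of finite presentability for all these splittings.
Recall that a group is of {\it type $F_\infty$} if it has a classifying space with finitely many cells in each dimension.

\begin{theorem}
\label{thm:main}
The Goeritz group of a strongly irreducible Heegaard splitting of a closed orientable hyperbolic $3$-manifold is finitely presented.
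More precisely, it is of type $F_\infty$, and it has a subgroup of finite index whose classifying space is dominated by a finite complex.
\end{theorem}

An unstabilized splitting of an irreducible non-Haken manifold is strongly irreducible, by \cite{CG} and \cite{Wd1}.
This gives the following.

\begin{corollary}
Every unstabilized Heegaard splitting of a closed orientable non-Haken hyperbolic $3$-manifold has a finitely presented Goeritz group.
In particular, this holds for every splitting of minimal genus.
\end{corollary}

Up to finite index, $\G$ is the fundamental group of the space of surfaces isotopic to $\Sigma$.
We extend a family of such surfaces to a family of sweepouts, and let all the leaves move by mean curvature.
Low leaves pinch a meridian of $V$, high leaves pinch a meridian of $W$, and strong irreducibility forces some leaves in between to survive.
Since the flow preserves the order of the leaves, the surviving leaves with no small essential loops form an {\it interval} in each sweepout at each large time.
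We can therefore select one of them continuously, however many parameters the family has.
The selected leaves have uniformly bounded area, and this yields a domination by a finite complex.

Three ideas in the proof come from earlier work.
Labeling the leaves of a sweepout by the side to which they compress goes back to Rubinstein and Scharlemann \cite{RS}.
Surfaces of bounded area without small compressions were reduced to finitely many combinatorial types in \cite{CGK} and \cite{Ig1}.
One-parameter families of flows that join two different neck pinches were studied by Chu and Sun \cite{CS}.
The analytic input is the theory of mean curvature flow through singularities, in particular the multiplicity one theorem of Bamler and Kleiner \cite{BK}.
We quote it, for a closed ambient manifold, as Theorem \ref{thm:quoted}.

From now on, $M$ is a closed orientable hyperbolic $3$-manifold and $(V,W;\Sigma)$ is a strongly irreducible splitting of genus $g$.
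Then $g\geq 2$, and by Dehn's lemma no essential simple closed curve on $\Sigma$ is null-homotopic in both $V$ and $W$.
Surfaces are smooth and embedded, and the genus of a disconnected surface is the sum of the genera of its components.
We write $B(z,r)$ for an open metric ball, and we fix $\eps>0$ such that $10\eps$ is less than the injectivity radius of $M$.

\section{Heegaard surfaces of bounded area}
\label{sec:surfaces}

A {\it $\Sigma$-surface} is the image $S$ of $\Sigma$ under a diffeomorphism isotopic to the identity, together with the images $V(S)$ and $W(S)$ of the two sides.
A {\it frame} of $S$ is a union $K=K_V\cup K_W$, where $K_V$ and $K_W$ are spines of $V(S)$ and $W(S)$, that is, graphs having these handlebodies as regular neighborhoods.
Then $M-K\cong\Sigma\times\mathbb R$, and the inclusions $S\subset M-K$, $V(S)\subset M-K_W$ and $W(S)\subset M-K_V$ are homotopy equivalences.
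By a frame we mean a frame of some $\Sigma$-surface.

\begin{lemma}
\label{lem:frame}
Let $K$ be a frame, and let $Y\subset M-K$ be a closed surface of genus at most $g$ that separates $K_V$ from $K_W$.
Then one component of $Y$ is a $\Sigma$-surface with frame $K$, and the others are spheres bounding balls in $M-K$.
Two disjoint $\Sigma$-surfaces with frame $K$ cobound a product in $M-K$.
\end{lemma}

\begin{proof}
Some component $S$ of $Y$ separates the ends of $\Sigma\times\mathbb R$.
It projects to $\Sigma$ with degree $\pm1$, so its genus is at least $g$.
Thus its genus is $g$ and the other components are spheres.
The surface $S$ is incompressible in $\Sigma\times\mathbb R$, since a compression would give a surface of smaller genus separating the ends.
The lemma follows because $\Sigma\times\mathbb R$ is irreducible and its closed incompressible surfaces are isotopic to unions of level surfaces \cite{Wd2}.
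\end{proof}

The next lemma is in the spirit of Scharlemann's local detection theorem \cite{Sc}.

\begin{lemma}
\label{lem:ball}
Let $S$ be a $\Sigma$-surface, and let $B\subset M$ be a closed $3$-ball whose boundary is transverse to $S$.
\begin{enumerate}
\item Every component of $S\cap B$ is planar.
\item If some loop in $V(S)\cap B$ is not null-homotopic in $V(S)$, then some circle of $S\cap\partial B$ is not null-homotopic in $V(S)$. The same holds for $W(S)$.
\item The hypothesis of {\rm(2)} cannot hold for both $V(S)$ and $W(S)$.
\item If some loop in $S\cap B$ is not null-homotopic in $S$, then some circle of $S\cap\partial B$ fails to be null-homotopic in one of $V(S)$ and $W(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Lemma 2.2]{Sc}, a circle on $S$ that bounds a disk in $M$ transverse to $S$ also bounds a disk in $V(S)$ or in $W(S)$.
The circles of $S\cap\partial B$ are disjoint.
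So, by strong irreducibility, they all bound disks on one and the same side.
Hence (3) follows from (2).

For (1), assume that the circles bound disks in $V(S)$, and choose these disks to be disjoint.
A component $P$ of $S\cap B$, capped off with copies of the disks, bounds one of the handlebodies into which they cut $V(S)$.
If $P$ has positive genus, it therefore contains a circle that meets a meridian disk of $V(S)$ exactly once.
Push this circle slightly into $V(S)$ to obtain a knot in $B$.
Then $S$ is a Heegaard surface of the exterior of the knot.
This exterior is reducible since $M\neq\mathbb S^3$.
By Haken's lemma \cite{CG}, an essential circle on $S$ bounds disks on both sides, a contradiction.

For (2), suppose that all circles of $S\cap\partial B$ are null-homotopic in $V(S)$.
By (1), the inclusion $S\cap B\to V(S)$ is then null-homotopic, so it extends to a map $W(S)\cap B\to V(S)$.
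Thus the inclusion $V(S)\cap B\to V(S)$ extends over the simply connected space $B$.

For (4), if every circle of $S\cap\partial B$ is null-homotopic on both sides, then every such circle is inessential in $S$.
By (1), all loops in $S\cap B$ are then null-homotopic in $S$.
\end{proof}

A {\it marking} of a $\Sigma$-surface $S$ is an isotopy class of homeomorphisms $m\colon\Sigma\to S$ that extend to orientation-preserving homeomorphisms $(M,V)\to(M,V(S))$.
The group $\G$ acts simply transitively on the markings of $S$ from the right.
Two $\Sigma$-surfaces $S$ and $S'$ are {\it parallel} if they are disjoint and have a common frame.
The product between them then gives an isotopy class $h_{S,S'}\colon S\to S'$, which carries markings to markings.
We call a $\Sigma$-surface $S$ {\it bounded} if $\Area(S)\leq4\pi g$ and every loop on $S$ lying in a ball of radius $\eps$ is null-homotopic in $S$.

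\begin{lemma}
\label{lem:finite}
One can choose a marking $m_S$ of each bounded $\Sigma$-surface $S$, and a finite set $F\subset\G$, such that $h_{S,S'}\,m_S\in m_{S'}F$ whenever $S$ and $S'$ are bounded and parallel.
\end{lemma}

\begin{proof}
Fix a smooth triangulation $\mathcal T$ of $M$ whose simplices have diameter less than $\eps/2$.
Take a smooth family $\theta_a$ of diffeomorphisms close to the identity, parametrized by a closed Euclidean ball, such that $a\mapsto\theta_a(y)$ is a submersion for every $y\in M$ and the simplices of $\theta_a(\mathcal T)$ still have diameter less than $\eps/2$.
By the coarea formula, the average over $a$ of the number of points in which a surface meets the $1$-skeleton of $\theta_a(\mathcal T)$ is at most a constant times its area.
So there is a number $n$ such that every closed surface of area at most $8\pi g$ is transverse to some $\theta_a(\mathcal T)$ and meets its $1$-skeleton in at most $n$ points.

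Let $Y$ be a bounded $\Sigma$-surface or a union of two parallel ones, and choose such a triangulation.
Perform surgery on $Y$ along its circles of intersection with the interiors of the $2$-simplices, innermost first.
Then perform surgery just inside each $3$-simplex, again innermost first, so that every remaining circle on its boundary is capped off by a disk.
The surgery curves are disjoint circles on $Y$.
Each lies in a simplex, and so is inessential in $Y$.
Thus each surgery splits off a sphere, which we discard.
This sphere bounds a ball, and a ball contains no $\Sigma$-surface.
Hence the surface $N$ that remains is obtained from $Y$ by an isotopy that moves only a union of disks in $Y$.
It meets the $2$-simplices in arcs and the $3$-simplices in disks.

The intersection of $N$ with the $2$-skeleton is a graph $\Gamma$ that also lies on $Y$ and is fixed by the isotopy.
It cuts $Y$ into disks, and its edges have diameter less than $\eps/2$.
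Since $N$ meets the $1$-skeleton in at most $n$ points, there are only finitely many triples $(M,Y,\Gamma)$ up to homeomorphisms preserving the orientation and the sides.
Consequently there is a finite set $\mathcal C$ of cell decompositions of $\Sigma$ with the following property.
Call a marking {\it adapted} if some representative of it maps all the edges of some member of $\mathcal C$ to sets of diameter less than $\eps/2$.
Then every bounded $\Sigma$-surface has an adapted marking, and every bounded parallel pair $S,S'$ has a marking $m$ of $S$ such that both $m$ and $h_{S,S'}\,m$ are adapted.

Now let $m_1$ and $m_2$ be adapted markings of one bounded surface $S$, and let $\Gamma_1,\Gamma_2\subset S$ be the corresponding graphs.
An edge $e$ of $\Gamma_2$, together with the edges of $\Gamma_1$ that meet it, lies in a connected subset of $S$ within a ball of radius $\eps$.
This subset lifts homeomorphically to the universal cover of $S$.
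So a lift of $e$ meets at most one lift of each edge of $\Gamma_1$.
A fixed finite generating set of $\pi_1(\Sigma)$ is represented in each member of $\mathcal C$ by based edge loops of bounded length.
The lifts of their $m_2$-images, starting from a common point, therefore cross a bounded number of cells of the lift of $\Gamma_1$.
Thus, up to a common conjugation, $m_1^{-1}m_2$ sends the generators to words whose length is bounded in terms of $\mathcal C$.
Since $\G$ embeds in $\operatorname{Out}(\pi_1(\Sigma))$, the element $m_1^{-1}m_2$ lies in a finite set $F_1$ independent of $S$.

Let $m_S$ be any adapted marking of $S$, and let $F=F_1F_1$.
\end{proof}

\section{The level set flow of a surface}
\label{sec:flow}

For a continuous function $f$ on $M$, let $u\colon M\times[0,\infty)\to\mathbb R$ be the continuous viscosity solution of the level set equation for mean curvature flow with $u(\cdot,0)=f$; see \cite{CGG}, \cite{ES} and \cite{Il}.
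The map $f\mapsto u$ preserves the order and does not increase the uniform distance.
The set $\{u(\cdot,\tau)\leq t\}$ depends only on $\{f\leq t\}$, monotonically, and is called its {\it level set flow} at time $\tau$.

In this section we fix $f$ and $t$, and put
$$V_\tau=\{u(\cdot,\tau)<t\},\qquad Y_\tau=\{u(\cdot,\tau)=t\},\qquad W_\tau=\{u(\cdot,\tau)>t\}.$$
We assume that $Y_0$ is a closed surface of genus $g$ and is the common boundary of $V_0$ and $W_0$.
The boundaries of $\{u\leq t\}$ and $\{u\geq t\}$ in $M\times[0,\infty)$ are the {\it outer} and {\it inner flows}.
A point of the outer flow is {\it regular} if the flow is a smooth mean curvature flow near it, and a time is {\it regular} if all points at that time are regular.
A singular point is {\it generic} if its tangent flows are shrinking round spheres or cylinders of multiplicity one.

\begin{theorem}
\label{thm:quoted}
The following hold.
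\begin{enumerate}
\item {\rm(\cite[Theorems 1.1 and 1.2]{BK}, \cite[Theorem A.1]{HMW})}
The outer flow is the support of a unit-regular, cyclic, integral Brakke flow starting from $Y_0$.
Almost every time is regular, and the slice at a regular time has multiplicity one and genus at most $g$.
Every tangent flow is given by a smooth, properly embedded self-shrinker in $\mathbb R^3$ with multiplicity one.
\item {\rm(\cite{Bre})}
A properly embedded self-shrinker in $\mathbb R^3$ on which any two loops have even intersection number is a plane, a round sphere or a round cylinder.
\item {\rm(\cite[Theorem 1.9]{CHH}, \cite{HW})}
If all singular points at times at most $T$ are generic, then the outer flow, the inner flow and $\{u=t\}$ coincide up to some time greater than $T$.
\item {\rm(\cite[Theorems 1.2 and 1.7]{CHH})}
In the situation of {\rm(3)}, let $(z,T)$ be a singular point.
If the inside of the shrinking sphere or cylinder corresponds to the side $V_\tau$, then there is $a>0$ such that
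$$(V_{\tau'}\cup Y_{\tau'})\cap B(z,a)\subset V_\tau\quad\text{for } T-a^2<\tau<\tau'<T+a^2,$$
and likewise for the side $W_\tau$.
Every non-empty limit of parabolic blow-ups centered at points converging to $(z,T)$ is a static plane, a translating bowl, a shrinking round sphere, a shrinking round cylinder or an ancient oval.
\end{enumerate}
\end{theorem}

The papers \cite{BK}, \cite{CHH} and \cite{HW} are written for a Euclidean ambient space.
The extension to closed Riemannian manifolds, which is the form we use, is stated at the end of \cite[Section 1.2]{BK}, in \cite[footnote 6]{CHH} and in \cite[Section 2]{HW}.
The statement in \cite{HMW} is already for Riemannian $3$-manifolds.

We also use three standard consequences of the monotonicity formula and the local regularity theorem (\cite{Bra}, \cite{Wh}).
When unit-regular integral Brakke flows converge, limits of points of their supports lie in the support of the limit.
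The convergence is smooth wherever the limit is smooth of multiplicity one.
Finally, given $\sigma>0$, an integral Brakke flow in $M$ of sufficiently small initial area vanishes before time $\sigma$.

\begin{lemma}
\label{lem:local}
Suppose that all singular points at times at most $T$ are generic, and let $Z\subset Y_T$ be the singular set at time $T$.
\begin{enumerate}
\item Near a regular point at a time $\tau\leq T$, the set $V_\tau$ lies on one side of $Y_\tau$ and $W_\tau$ lies on the other.
\item For every $\delta>0$, the set $Z$ is covered by finitely many open balls $B_i$, with centers in $Z$ and radii less than $\delta$, such that $Y_T\cap\partial B_i\cap\partial B_j=\emptyset$ for $i\neq j$.
\item Let $z\in Z$. After exchanging $V$ and $W$ if necessary, there are arbitrarily small $r>0$ such that $B=B(z,3r)$ has the following properties.
\begin{enumerate}
\item For $T-r^2\leq\tau\leq T+r^2$, the sets $V_\tau\cap B$ decrease and the sets $W_\tau\cap B$ increase.
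\item Every loop in $V_{T-r^2}\cap B$ is null-homotopic in $V_{T-r^2}$.
\item $B\subset W_{T+r^2}$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{thm:quoted} (3), the set $\{u=t\}$ is the boundary of both $\{u\leq t\}$ and $\{u\geq t\}$ at these times.

\smallskip
\noindent(2) We first claim that, given $\eta>0$, for all small $r$ and all $z\in Z$ the set $Y_T\cap B(z,4r)$ lies within distance $\eta r$ of a diameter of that ball.
Otherwise there are counterexamples with $r_k\to0$ and, since $Z$ is compact, with $z_k\to z\in Z$.
A subsequence of the blow-ups by $1/r_k$ at $(z_k,T)$ converges to one of the flows in Theorem \ref{thm:quoted} (4).
The limit is singular at the origin at time zero, because the points $(z_k,T)$ are singular.
So it is a sphere, a cylinder or an oval that becomes extinct at time zero.
Its support at that time lies in a line through the origin, a contradiction.

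Let $z_1,\dots,z_k$ be a maximal $r$-separated subset of $Z$.
For small $r$, each $z_i$ is within distance $6r$ of at most $c$ others, where $c$ is a universal constant.
We choose radii $r_i\in[2r,3r]$ in turn and put $B_i=B(z_i,r_i)$.
By the claim, with $\eta$ small, each $Y_T\cap\partial B_j$ lies in two sets of diameter at most $4\eta r$.
Requiring $\partial B_i$ to miss these sets for all $j<i$ excludes a set of radii of measure at most $8c\eta r$.
So the choice is possible if $8c\eta<1$, and we take $3r<\delta$.

\smallskip
\noindent(3) Assume that the inside of the tangent flow corresponds to $V$, and let $r$ run through a sequence of scales defining the tangent flow.
Then (a) follows from Theorem \ref{thm:quoted} (4).
After rescaling by $1/r$, the set $V_{T-r^2}$ converges smoothly on compact sets to a ball of radius $2$ or a solid cylinder of radius $\sqrt2$ about the origin.
This gives (b), and shows that $B$ meets $W_{T-r^2}$.
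By (a), the ball $B$ meets $W_{T+r^2}$.
The tangent flow is empty at positive times, so $B$ misses $Y_{T+r^2}$.
This proves (c).
\end{proof}

\begin{lemma}
\label{lem:area}
At a regular time $\tau$, the slice of the outer flow has area at most
$$4\pi(g-1)+\frac{\Area(Y_0)}{1+4\tau}.$$
\end{lemma}

\begin{proof}
Let $a(\tau)$ be the mass of the Brakke flow minus $4\pi(g-1)$.
A surface in $M$ with principal curvatures $\kappa_1,\kappa_2$ and mean curvature $H=\kappa_1+\kappa_2$ has Gauss curvature $-1+\kappa_1\kappa_2\leq-1+H^2/4$.
At a regular time the slice has Euler characteristic at least $2-2g$, so the Gauss--Bonnet theorem gives $\int H^2\geq4a$.
By Brakke's inequality, $a$ is non-increasing and
$$a(\tau)\leq a(0)-4\int_0^\tau a(s)\,ds\leq a(0)-4\tau a(\tau).$$
Since $a(0)\leq\Area(Y_0)$, the lemma follows.
\end{proof}

\section{The flow of a family of sweepouts}
\label{sec:sweepouts}

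Let $\mathcal H$ be the space of $\Sigma$-surfaces with the $C^\infty$ topology.
In this section, $X$ is a smooth manifold, not necessarily compact, and $x\mapsto S_x$ is a continuous map $X\to\mathcal H$.
The orbit map from the identity component $\Diff_0(M)$ to $\mathcal H$ is a fibration \cite{JM}.
So a family of $\Sigma$-surfaces over a closed ball can be written as $\theta_x(\Sigma)$, with $\theta_x\in\Diff_0(M)$ continuous in $x$.

We call a $\Sigma$-surface $S$ {\it $V$-collapsing} if there are a time $\sigma\in(0,1)$ and a loop $\ell$ in a ball of radius less than $\eps$ with the following properties.
The loop $\ell$ lies in $W(S)$ and is not null-homotopic there, and the level set flow of $V(S)$ misses $\ell$ during $[0,\sigma]$ and is empty at time $\sigma$.
This property passes to parallel surfaces inside $V(S)$, and it is open by the continuity of $u$.
We define {\it $W$-collapsing} surfaces symmetrically.

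\begin{lemma}
\label{lem:sweepout}
The family $S_x$ extends to a continuous family $S_{x,t}$, $t\in[-1,1]$, such that $S_{x,0}=S_x$, the surface $S_{x,-1}$ is $V$-collapsing, the surface $S_{x,1}$ is $W$-collapsing, and $V(S_{x,t})$ lies in the interior of $V(S_{x,t'})$ for $t<t'$.
\end{lemma}

\begin{proof}
We first note that, for any frame $K$, the boundary of a sufficiently thin regular neighborhood of $K_V$ is $V$-collapsing.
Let $\ell$ be a small meridian of a non-separating edge of $K_V$.
It is not null-homotopic in $M-K_V$, by strong irreducibility.
Choose $\sigma$ so that the flow of some neighborhood of $K_V$ misses $\ell$ during $[0,\sigma]$.
A smaller regular neighborhood with very small boundary area has empty outer flow at time $\sigma$.
Its level set flow at that time is then empty or all of $M$, and it misses $\ell$, so it is empty.

Fix an isotopy $h_s$, $s\in[0,\infty)$, of $M$ with $h_0=\mathrm{id}$ that shrinks $V$ strictly monotonically toward a spine.
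By the above, for any compact set of $\theta\in\Diff_0(M)$ there is $s>0$ such that all the surfaces $\theta h_s(\Sigma)$ are $V$-collapsing.

Take a locally finite family of closed balls $D_1,D_2,\dots$ in $X$, and continuous functions $\lambda_i\colon X\to[0,1]$ supported in their interiors, such that at each point some $\lambda_i$ equals $1$.
We shrink the handlebodies $V(S_x)$ in stages.
At the $i$th stage, write the current surfaces over $D_i$ as $\theta_x(\Sigma)$, choose $s_i>0$ as above, and move along $\theta_xh_s(\Sigma)$ for $0\leq s\leq\lambda_i(x)s_i$.
Near each $x$ only finitely many stages are non-constant.
So their concatenation is a continuous family of monotone paths, each ending at a $V$-collapsing surface.
Reparametrize each path by enclosed volume, rescaled affinely to run from $0$ to $-1$.
The same construction in $W(S_x)$ gives the surfaces with $t\in[0,1]$.
\end{proof}

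Let $f_x\colon M\to[-1,1]$ be equal to $t$ on $S_{x,t}$, to $-1$ on $V(S_{x,-1})$ and to $1$ on $W(S_{x,1})$.
Let $u_x$ be the solution with initial value $f_x$.
It is jointly continuous in all its variables.
For $p=(x,t,\tau)\in X\times(-1,1)\times[0,\infty)$, let $V_p$, $Y_p$ and $W_p$ be the sets where $u_x(\cdot,\tau)$ is less than, equal to and greater than $t$.
A compact subset of $V_p$ or $W_p$ lies in $V_q$ or $W_q$, respectively, for all $q$ near $p$.

We say that $p$ {\it carries} a frame $K$ if $K_V\subset V_p$ and $K_W\subset W_p$.
This is an open condition.
The {\it lifetime} $T(x,t)\in(0,\infty]$ of the leaf $(x,t)$ is the first time $\tau$ at which $(x,t,\tau)$ carries no frame, and is $\infty$ if there is no such time.
The function $T$ is lower semicontinuous, so
$$\Omega=\{(x,t,\tau):\tau<T(x,t)\}$$
is open.

\begin{lemma}
\label{lem:generic}
All singular points of the outer flow of $S_{x,t}$ at times at most $T(x,t)$ are generic.
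\end{lemma}

\begin{proof}
At a regular time before $T(x,t)$, the slice of the outer flow has genus at most $g$ and separates the two graphs of a frame.
By Lemma \ref{lem:frame}, it consists of a $\Sigma$-surface and spheres.
By Lemma \ref{lem:ball} (1), any two loops on it that lie in a common ball have even intersection number.
The self-shrinker of a tangent flow has multiplicity one, so each compact part of it is a smooth limit of rescaled pieces of such slices.
Theorem \ref{thm:quoted} (2) now applies, and a plane occurs only at a regular point.
\end{proof}

Thus Lemma \ref{lem:local} applies to every leaf up to and including its lifetime.
We call $p=(x,t,\tau)\in\Omega$ {\it regular} if $\tau$ is a regular time of the flow of $S_{x,t}$.
The regular points are dense in $\Omega$.
For regular $p$, the set $Y_p$ consists of a $\Sigma$-surface $S_p$ and some spheres.
Every frame carried by $p$ is a frame of $S_p$ and misses the balls bounded by the spheres.
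Outside these balls, $V_p$ and $W_p$ agree with the interiors of $V(S_p)$ and $W(S_p)$.

Let $p\in\Omega$ carry $K$.
A loop $\ell\subset W_p$ is {\it essential at $p$} if it is not null-homotopic in $M-K_V$.
This does not depend on $K$.
Indeed, two given frames are both carried by a nearby regular point $q$ with $\ell\subset W_q$.
Either $\ell$ lies in one of the balls bounded by spheres of $Y_q$, or it lies in $W(S_q)$ and the condition says that it is not null-homotopic there.
It follows that being essential is a locally constant property of $\ell$ on the open set $\{p\in\Omega:\ell\subset W_p\}$.

Let $\rho_W(p)$ be the infimum of the radii $r\leq2\eps$ of balls that contain an essential loop of $W_p$, and put $\rho_W(p)=2\eps$ if there is no such ball.
We define essential loops of $V_p$ and the number $\rho_V(p)$ symmetrically.

The following observation will be used twice.
Let $B_i$ be balls as in Lemma \ref{lem:local} (2) for a slice $Y_p$, and let $S$ be a $\Sigma$-surface in a sufficiently small neighborhood of $Y_p$.
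After an arbitrarily small change of the radii, $S$ meets the spheres $\partial B_i$ in pairwise disjoint circles.
Suppose that all these circles are null-homotopic in $S$.
Then one of the pieces into which they cut $S$ has genus $g$, and the rest of $S$ is a disjoint union of disks, each bounded by one of the circles.
We call this piece the {\it main part} of $S$.
By Lemma \ref{lem:ball} (1), it lies outside all the balls $B_i$.

\begin{lemma}
\label{lem:rho}
The functions $\rho_V$ and $\rho_W$ are continuous on $\Omega$, and
$$\max\{\rho_V,\rho_W\}=2\eps.$$
If $p$ is regular and $\rho_V(p),\rho_W(p)>\eps$, then every loop on $S_p$ lying in a ball of radius $\eps$ is null-homotopic in $S_p$.
\end{lemma}

\begin{proof}
Both functions are upper semicontinuous, since an essential loop remains essential at nearby points.
If both were less than $2\eps$ somewhere, this would also happen at a regular point.
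Any two balls of radius less than $2\eps$ lie in a common embedded ball, so this contradicts Lemma \ref{lem:ball} (3).
The last assertion follows from Lemma \ref{lem:ball} (4), by pushing the circle given there slightly off $S_p$.

It remains to prove lower semicontinuity.
Suppose that $p_k\to p$ in $\Omega$ and $\rho_W(p_k)<r<2\eps$.
We may assume that the $p_k$ are regular.
By Lemma \ref{lem:ball} (2), there is a loop $c_k\subset S_{p_k}$, lying in a ball of radius $r$, that is not null-homotopic in $W(S_{p_k})$.

Let $p$ carry $K$, let $2\delta$ be less than the distance from $Y_p$ to $K$, and take balls $B_i$ for $Y_p$ as in Lemma \ref{lem:local} (2).
For large $k$, the point $p_k$ carries $K$.
The circles of $S_{p_k}\cap\partial B_i$ are null-homotopic in $M-K$, and hence in $S_{p_k}$.
So $S_{p_k}$ has a main part.
Replace the arcs of $c_k$ in the complementary disks by arcs in their boundaries.
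This gives a homotopic loop $c_k'$ in the main part, lying in a ball of radius $r+2\delta$.

As $k\to\infty$, the main parts approach the compact set $Y_p-\bigcup B_i$, which consists of regular points.
So for large $k$ the loop $c_k'$ lies in a thin collar of the smooth part of $Y_p$.
By Lemma \ref{lem:local} (1), it can be pushed into $W_p$ along this collar, moving less than $\delta$ and missing $K$.
The resulting loop is essential at $p$.
Thus $\rho_W(p)\leq r+3\delta$, and $\delta$ is arbitrary.
The proof for $\rho_V$ is the same.
\end{proof}

Next we describe how a lifetime ends.
A leaf $(x,t)$ has a {\it $V$-pinch} on $[\sigma,\sigma']$ if $\sigma<T(x,t)$ and there is a loop, in a ball of radius less than $\eps$, that lies in $W_{(x,t,\tau)}$ for all $\tau\in[\sigma,\sigma']$, is essential at $(x,t,\sigma)$, and is null-homotopic in $W_{(x,t,\sigma')}$.
One should think of this loop as encircling a neck of $V$.
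An essential loop of $W_p$ is not null-homotopic in $W_p$, being essential is locally constant, and $W_{(x,t,\tau)}$ grows as $t$ decreases.
So a $V$-pinch on $[\sigma,\sigma']$ has the following consequences.
\begin{enumerate}
\item[(P1)] $T(x,t)\leq\sigma'$, and $\rho_W(x,t,\tau)<\eps$ for $\sigma\leq\tau<T(x,t)$.
\item[(P2)] All nearby leaves have a $V$-pinch on $[\sigma,\sigma']$.
\item[(P3)] If $t'<t$ and $T(x,\cdot)>\sigma$ on $[t',t]$, then $(x,t')$ has a $V$-pinch on $[\sigma,\sigma']$.
\end{enumerate}
A {\it $W$-pinch} is defined symmetrically, and has the symmetric consequences.

\begin{lemma}
\label{lem:pinch}
If $T=T(x,t)$ is finite, then $(x,t)$ has either $V$-pinches or $W$-pinches on arbitrarily short intervals containing $T$.
No leaf has pinches of both kinds.
\end{lemma}

\begin{proof}
The last assertion follows from (P1) and Lemma \ref{lem:rho}.
For the first, we drop $x$ and $t$ from the notation.
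We claim that there are regular times $\tau_k\nearrow T$ and loops $c_k\subset S_{\tau_k}$, not null-homotopic in $S_{\tau_k}$, whose diameters tend to zero.

Suppose not.
Take balls $B_i$ for $Y_T$ as in Lemma \ref{lem:local} (2), with $\delta$ small.
For regular $\tau<T$ close to $T$, the surface $S_\tau$ then has a main part.
Let $\Gamma$ be a graph in the main part that cuts $S_\tau$ into disks.
The flow is smooth near the compact set $Y_T-\bigcup B_i$, up to and including time $T$.
So if $\tau$ is close enough to $T$, pushing $\Gamma$ a small fixed distance in the two normal directions gives graphs
$$\Gamma_V\subset V_\tau\cap V_T\quad\text{and}\quad\Gamma_W\subset W_\tau\cap W_T.$$
Every neighborhood of $\Gamma_V$ contains a spine of $V(S_\tau)$.
Indeed, $\Gamma_V$ cuts a parallel copy of $S_\tau$ into disks.
By general position, a spine can be isotoped into a thin collar of this copy, then off the collar fibers through the centers of the disks, and then into the given neighborhood.
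The same holds for $\Gamma_W$.
Thus $(x,t,T)$ carries a frame, contrary to the definition of $T$.
This proves the claim.

Passing to a subsequence, the loops $c_k$ converge to a point $z\in Y_T$.
This point is singular, since near a regular point the slices are disks.
By Lemma \ref{lem:ball} (4), there are essential loops $\ell_k$ of $V_{\tau_k}$ or of $W_{\tau_k}$ that also converge to $z$.
By symmetry, assume that Lemma \ref{lem:local} (3) holds at $z$ as stated, and take $r$ and $B$ as there with $3r<\eps$ and $r^2<T$.
For large $k$ we have $\ell_k\subset B$ and $\tau_k>T-r^2$.

If $\ell_k\subset V_{\tau_k}$, then by (a) it lies in $V_\tau$ for all $\tau\in[T-r^2,\tau_k]$.
So it is essential at time $T-r^2$, contradicting (b).
Hence $\ell_k\subset W_{\tau_k}$.
By (a) and (c), it gives a $V$-pinch on $[\tau_k,T+r^2]$.
Since $r$ can be arbitrarily small, the lemma follows.
\end{proof}

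Accordingly, each leaf of finite lifetime is of {\it type $V$} or of {\it type $W$}.
We can now prove the main result of this section.

\begin{theorem}
\label{thm:interval}
For every $x\in X$ and every $\tau\geq1$, the set of $t$ such that $p=(x,t,\tau)$ lies in $\Omega$ and satisfies $\rho_V(p),\rho_W(p)>\eps$ is a non-empty open interval.
\end{theorem}

\begin{proof}
Fix $x$ and write $T(t)=T(x,t)$.
By Lemma \ref{lem:pinch}, (P1) and (P2), the function $T\colon(-1,1)\to(0,\infty]$ is upper semicontinuous, and hence continuous.
By (P2), the leaves of type $V$ and those of type $W$ form disjoint open sets.
The leaves near $-1$ are $V$-collapsing, so they are of type $V$ with $T<1$.
Likewise, the leaves near $1$ are of type $W$ with $T<1$.
Since $(-1,1)$ is connected, there is a leaf $t_\infty$ with $T(t_\infty)=\infty$.

By Lemma \ref{lem:pinch}, (P1) and (P3), we also have the following.
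\begin{enumerate}
\item[($*$)] Suppose that the minimum of $T$ on $[t_1,t_2]$ is finite and is attained at $t$.
If $t$ is of type $V$, then $T(t_1)=T(t)$.
If $t$ is of type $W$, then $T(t_2)=T(t)$.
\end{enumerate}
Hence $J=\{t:T(t)>\tau\}$ is an interval $(t_-,t_+)$ containing $t_\infty$.
Since $\tau\geq1$, its endpoints lie in $(-1,1)$, and $T(t_\pm)=\tau$.
Applying ($*$) to $[t_-,t_\infty]$ shows that $t_-$ is of type $V$.
By (P2) and (P1), we have $\rho_W(x,t,\tau)<\eps$ for $t\in J$ near $t_-$.
In the same way, $\rho_V(x,t,\tau)<\eps$ for $t\in J$ near $t_+$.

An essential loop of $W_{(x,t,\tau)}$ remains essential when $t$ decreases within $J$.
So $\rho_W$ is non-decreasing on $J$, and similarly $\rho_V$ is non-increasing.
The set in the theorem is therefore an open interval.
By Lemma \ref{lem:rho}, the continuous function $\rho_W-\rho_V$ is negative near $t_-$ and positive near $t_+$.
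Where it vanishes, both functions equal $2\eps$.
Thus the interval is non-empty.
\end{proof}

\section{The Goeritz group of a strongly irreducible splitting}
\label{sec:group}

We now prove Theorem \ref{thm:main}.
Let $\G_0$ be the kernel of $\G\to\pi_0(\Diff(M))$.
By Gabai \cite{Ga}, $\Diff(M)$ is homotopy equivalent to the finite group of isometries of $M$.
So $\G_0$ has finite index in $\G$, and $\Diff_0(M)$ is contractible.
By Johnson and McCullough \cite[Theorem 1]{JM}, it follows that $\mathcal H$ is aspherical and that transporting markings along loops gives an isomorphism $\pi_1(\mathcal H)\cong\G_0$.

The mapping class group of $\Sigma$ is virtually torsion-free.
Choose a torsion-free subgroup $\pi$ of finite index in $\G_0$, and let $X$ be the quotient of the Teichm\"uller space of $\Sigma$ by $\pi$.
Then $X$ is an aspherical manifold, and there is a map $x\mapsto S_x$ from $X$ to $\mathcal H$ that induces the inclusion $\pi\subset\G_0$.
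The markings of the surfaces $S_x$ form a principal $\G$-bundle $\widehat X\to X$.
One component $\widetilde X$ of $\widehat X$ has stabilizer $\pi$ and is the universal cover of $X$.

We apply Section \ref{sec:sweepouts} to this family.
For a frame $K$, let $\Omega_K$ be the open set of points of $\Omega$ that carry $K$.
Let $\mu(K)$ be the set of homotopy classes of maps $\Sigma\to M-K$ given by markings of $\Sigma$-surfaces with frame $K$.
The markings of any one such surface correspond bijectively to $\mu(K)$.
The next lemma says that markings can be followed through the singular times of the flow.

\begin{lemma}
\label{lem:bundle}
The products $\Omega_K\times\mu(K)$ glue to a principal $\G$-bundle $\widehat\Omega\to\Omega$ whose fiber over a regular point $q$ is the set of markings of $S_q$.
\end{lemma}

\begin{proof}
For a regular point $q\in\Omega_K\cap\Omega_{K'}$, the markings of $S_q$ give an equivariant bijection $\mu(K)\to\mu(K')$.
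It suffices to show that this bijection is the same for all regular $q$ near a given $p=(x,t,\tau)\in\Omega_K\cap\Omega_{K'}$.
The bijections then extend to locally constant transition functions, and the cocycle condition holds because it holds at regular points.

First decrease $t$ slightly, and then move to a much nearer regular point.
This gives a regular point $q_0\in\Omega_K\cap\Omega_{K'}$, arbitrarily close to $p$, with $S_{q_0}\subset V_p$.
For every regular $q$ close enough to $p$, the surface $S_q$ is disjoint from $S_{q_0}$.
By Lemma \ref{lem:frame}, the region between them is a product that misses both $K$ and $K'$.
So $q$ and $q_0$ give the same bijection.
\end{proof}

\begin{lemma}
\label{lem:transition}
Let $F$ be the finite set of Lemma \ref{lem:finite}.
There are an open cover $\{U_i\}$ of $X$ and sections $s_i$ of $\widehat X$ over $U_i$ such that $s_j\in s_iF^{-1}F$ at every point of $U_i\cap U_j$.
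\end{lemma}

\begin{proof}
Let $\tau(x)=1+\max_t\Area(S_{x,t})$, which is continuous in $x$.
Consider the pairs $(x,t)$ such that $(x,t,\tau(x))$ lies in $\Omega$ and satisfies $\rho_V,\rho_W>\eps$.
They form an open set by Lemma \ref{lem:rho}, and its fiber over each $x$ is a non-empty interval by Theorem \ref{thm:interval}.
A partition of unity gives a continuous section $t(x)$.
Put $p(x)=(x,t(x),\tau(x))$.
By Lemmas \ref{lem:area} and \ref{lem:rho}, the surface $S_q$ is bounded for every regular $q$ near $p(x)$.

The map $p\colon X\to\Omega$ is homotopic to $x\mapsto(x,0,0)$: first decrease the time to $0$, and then move $t(x)$ to $0$.
Hence $\widehat X$ is isomorphic to $p^*\widehat\Omega$, and we construct sections of the latter bundle.

Given $x_i\in X$, choose a frame $K_i$ carried by $p(x_i)$.
As in the proof of Lemma \ref{lem:bundle}, there is a regular point $q_i\in\Omega_{K_i}$ near $p(x_i)$ such that the surface $R_i=S_{q_i}$ is bounded and lies in $V_{p(x_i)}$.
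Let $U_i$ be the open set of $x$ such that $p(x)\in\Omega_{K_i}$ and $R_i\subset V_{p(x)}$.
The marking $m_{R_i}$ of Lemma \ref{lem:finite} determines an element of $\mu(K_i)$, and thus a section $s_i$ over $U_i$.
As $x_i$ varies, the sets $U_i$ cover $X$.

Let $x\in U_i\cap U_j$, and take a regular point $q$ very close to $p(x)$.
Then $S=S_q$ is bounded and is parallel to both $R_i$ and $R_j$.
The transition function at $p(x)$ is the same as at $q$, where $s_i$ and $s_j$ correspond to the markings $h_{R_i,S}\,m_{R_i}$ and $h_{R_j,S}\,m_{R_j}$ of $S$.
By Lemma \ref{lem:finite}, both markings lie in $m_SF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal R$ be the simplicial complex with vertex set $\G$ in which a finite set spans a simplex if $\gamma^{-1}\gamma'\in F^{-1}F$ for any two of its elements $\gamma,\gamma'$.
The group $\G$ acts on $\mathcal R$ from the left, with finite stabilizers and finitely many orbits of simplices.
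Since $\pi$ is torsion-free and has finite index, it acts freely, and $\mathcal R/\pi$ is a finite complex.

Let $\{\varphi_i\}$ be a locally finite partition of unity subordinate to the cover of Lemma \ref{lem:transition}.
For $y\in\widehat X$ over $x\in U_i$, define $\gamma_i(y)\in\G$ by $s_i(x)=y\,\gamma_i(y)$.
Then $\gamma_i(y)^{-1}\gamma_j(y)\in F^{-1}F$ whenever both are defined.
So
$$y\longmapsto\sum_i\varphi_i(x)\,\gamma_i(y)$$
is a continuous map $\widehat X\to\mathcal R$.
It is equivariant for the left action $\gamma\cdot y=y\gamma^{-1}$, and it restricts to a $\pi$-equivariant map $\widetilde X\to\mathcal R$.

Since $\widetilde X$ is contractible, every free $\pi$-complex has an equivariant map to $\widetilde X$, unique up to equivariant homotopy.
We therefore obtain maps
$$X\longrightarrow\mathcal R/\pi\longrightarrow X$$
whose composition is homotopic to the identity.
Thus the classifying space $X$ of $\pi$ is dominated by a finite complex.
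By Wall \cite{Wa}, the group $\pi$ is finitely presented and $X$ is homotopy equivalent to a complex with finite skeleta.
So $\pi$ is of type $F_\infty$, and so is its finite extension $\G$.
\end{proof}

\begin{remark}
The hyperbolic structure was used in two places: for the area bound of Lemma \ref{lem:area}, and for the homotopy type of $\Diff(M)$.
Section \ref{sec:sweepouts} applies to any Riemannian metric on a closed orientable $3$-manifold with a strongly irreducible splitting of genus at least two.
In particular, each sweepout constructed there has a leaf of infinite lifetime, whose flow at every regular time consists of a surface isotopic to $\Sigma$ and some spheres.
The argument does not decide finite presentability for Seifert fibered or toroidal manifolds, and it does not produce explicit relations.
\end{remark}

\begin{thebibliography}{HMW}

\bibitem[Ak]{Ak} E. Akbas, \emph{A presentation for the automorphisms of the $3$-sphere that preserve a genus two Heegaard splitting}, Pacific J. Math. \textbf{236} (2008), 201--222.

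\bibitem[BK]{BK} R. H. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[Bra]{Bra} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Math. Notes 20, Princeton Univ. Press, 1978.

\bibitem[Bre]{Bre} S. Brendle, \emph{Embedded self-similar shrinkers of genus $0$}, Ann. of Math. (2) \textbf{183} (2016), 715--728.

\bibitem[CG]{CG} A. J. Casson and C. McA. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27} (1987), 275--283.

\bibitem[CGG]{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. \textbf{33} (1991), 749--786.

\bibitem[C]{C} S. Cho, \emph{Homeomorphisms of the $3$-sphere that preserve a Heegaard splitting of genus two}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1113--1123.

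\bibitem[CK1]{CK1} S. Cho and Y. Koda, \emph{The genus two Goeritz group of $\mathbb S^2\times\mathbb S^1$}, arXiv:1303.7145.

\bibitem[CK2]{CK2} S. Cho and Y. Koda, \emph{The mapping class groups of reducible Heegaard splittings of genus two}, arXiv:1702.05306.

\bibitem[CHH]{CHH} K. Choi, R. Haslhofer and O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. \textbf{228} (2022), 217--301; numbering as in arXiv:1810.08467.

\bibitem[CS]{CS} A. C.-P. Chu and A. Sun, \emph{Genus one singularities in mean curvature flow}, arXiv:2308.05923.

\bibitem[CGK]{CGK} T. H. Colding, D. Gabai and D. Ketover, \emph{On the classification of Heegaard splittings}, Duke Math. J. \textbf{167} (2018), 2833--2856.

\bibitem[ES]{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. \textbf{33} (1991), 635--681.

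\bibitem[Ga]{Ga} D. Gabai, \emph{The Smale conjecture for hyperbolic $3$-manifolds: $\mathrm{Isom}(M^3)\simeq\mathrm{Diff}(M^3)$}, J. Differential Geom. \textbf{58} (2001), 113--149.

\bibitem[Go]{Go} C. McA. Gordon, \emph{Problems}, Workshop on Heegaard Splittings, Geom. Topol. Monogr. \textbf{12} (2007), 401--411.

\bibitem[HW]{HW} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. \textbf{73} (2020), 558--580; arXiv:1704.00431.

\bibitem[HMW]{HMW} D. Hoffman, F. Mart\'in and B. White, \emph{Expanders for mean curvature flow and counterexamples to Ilmanen's genus-reduction conjecture}, arXiv:2605.09657.

\bibitem[Ig1]{Ig1} D. Iguchi, \emph{Thick isotopy property and the mapping class groups of Heegaard splittings}, arXiv:2008.11548.

\bibitem[Ig2]{Ig2} D. Iguchi, \emph{Finite presentations of the mapping class groups of once-stabilized Heegaard splittings}, arXiv:2203.14059.

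\bibitem[Il]{Il} T. Ilmanen, \emph{Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. \textbf{41} (1992), 671--705.

\bibitem[J]{J} J. Johnson, \emph{Mapping class groups of medium distance Heegaard splittings}, Proc. Amer. Math. Soc. \textbf{138} (2010), 4529--4535.

\bibitem[JM]{JM} J. Johnson and D. McCullough, \emph{The space of Heegaard splittings}, J. Reine Angew. Math. \textbf{679} (2013), 155--179.

\bibitem[JR]{JR} J. Johnson and H. Rubinstein, \emph{Mapping class groups of Heegaard splittings}, arXiv:math/0701119.

\bibitem[N]{N} H. Namazi, \emph{Big handlebody distance implies finite mapping class group}, arXiv:math/0406551.

\bibitem[RS]{RS} H. Rubinstein and M. Scharlemann, \emph{Comparing Heegaard splittings of non-Haken $3$-manifolds}, Topology \textbf{35} (1996), 1005--1026.

\bibitem[Sc]{Sc} M. Scharlemann, \emph{Local detection of strongly irreducible Heegaard splittings}, Topology Appl. \textbf{90} (1998), 135--147.

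\bibitem[Wd1]{Wd1} F. Waldhausen, \emph{Heegaard-Zerlegungen der $3$-Sph\"are}, Topology \textbf{7} (1968), 195--203.

\bibitem[Wd2]{Wd2} F. Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. (2) \textbf{87} (1968), 56--88.

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. (2) \textbf{81} (1965), 56--69.

\bibitem[Wh]{Wh} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) \textbf{161} (2005), 1487--1519.

\bibitem[Z]{Z} Y. Zou, \emph{Finiteness of mapping class groups and Heegaard distance}, arXiv:2303.02849.

\end{thebibliography}

\end{document}
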